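\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Fr}{{\rm Fr}}

\begin{document}

\title{\bf The distance-regular graphs of negative type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A distance-regular graph has negative type if it has classical parameters $(D,b,\alpha,\beta)$ with $b<-1$. We show that for $D\geq 4$, every such graph is a Hermitian dual polar graph or a Hermitian forms graph. This removes the infinite family left open by Weng in 1999. The main step is to show that for every odd prime power $q$ and every $D\geq 3$, the Hermitian dual polar graph ${}^2A_{2D-1}(q)$ has no hemisystem, which settles a problem of Vanhove. The obstruction lies in the fourth tensor power of the standard module, taken in the defining characteristic. We obtain it from the Woods Hole trace formula on a Grassmannian.
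\end{abstract}

\section{Introduction}

A central problem in algebraic combinatorics is to classify the $Q$-polynomial distance-regular graphs of large diameter \cite{BI,BCN,DKT}. Apart from the polygons, the known families of unbounded diameter have classical parameters $(D,b,\alpha,\beta)$, or are derived from graphs that do. For $D\geq3$ the parameter $b$ is an integer other than $0,-1$. The graphs with $b=1$ are known \cite[Theorem~6.1.1]{BCN}. This paper is about the case $b<-1$, called {\it negative type}.

Weng \cite{W99} proved that a graph of negative type with $D\geq4$, $a_1\neq0$, $c_2>1$ is a dual polar graph ${}^2A_{2D-1}(-b)$, or a Hermitian forms graph ${\rm Her}_{-b}(D)$, or else has classical parameters
\begin{align}\label{eq:weng}
\Bigl(D,\;-q,\;-\frac{q+1}{2},\;-\frac{1+(-q)^D}{2}\Bigr)
\end{align}
for an odd prime power $q$. The family \eqref{eq:weng} has a natural candidate. A {\it hemisystem} of ${}^2A_{2D-1}(q)$ is a set of vertices that contains exactly half of each maximal clique. Vanhove \cite{V} showed that a hemisystem induces a distance-regular graph with the parameters \eqref{eq:weng}. For $D=2$, hemisystems exist for every odd prime power $q$ \cite{Segre,CP}. Their existence for $D\geq3$ is asked about in \cite[Appendix~B, Problem~7]{Vthesis} and \cite[Problem~6.3]{BL}; see also \cite[Section~18.5]{DKT}.
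\medskip

\noindent We prove the following two theorems.

\begin{theorem}\label{thm:A}
Let $\Gamma$ be a distance-regular graph with classical parameters $(D,b,\alpha,\beta)$, where $D\geq4$ and $b<-1$. Then $-b$ is a prime power, and $\Gamma$ is either the dual polar graph ${}^2A_{2D-1}(-b)$ or the Hermitian forms graph ${\rm Her}_{-b}(D)$.
\end{theorem}

\begin{theorem}\label{thm:B}
Let $q$ be a prime power and let $D\geq3$. A set of vertices of ${}^2A_{2D-1}(q)$ that meets all maximal cliques in the same number of vertices is empty or the whole vertex set. In particular, there is no hemisystem.
\end{theorem}

\noindent Both bounds on $D$ are sharp. For Theorem \ref{thm:A} this is shown by the Witt graph for $M_{24}$, which has negative type and diameter $3$. As a consequence of Theorem \ref{thm:A}, we list the nonbipartite $Q$-polynomial distance-regular graphs with $D\geq4$ that have no parallelograms.
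\medskip

\noindent Our starting point is Terwilliger's study \cite{T} of the tensor power $V^{\otimes3}$ of the standard module $V$. In that work, as in \cite{CGS}, the Krein parameters tell which components of the tensor $\sum_x x\otimes x\otimes x$ vanish. We consider instead the tensor $\sum_x x\otimes x\otimes x\otimes x$ for the graph ${}^2A_5(q)$, and we work modulo the prime $p$ that divides $q$. Modulo $p$, an integral eigenvector for the least eigenvalue splits into a positive and a negative part. We show that the tensor vanishes whenever three of its four arguments have the same sign. This is incompatible with an eigenvector that has all entries $\pm1$, and Theorem \ref{thm:B} follows. To obtain Theorem \ref{thm:A}, we show that a graph with the parameters \eqref{eq:weng} and $D\geq4$ yields a hemisystem of ${}^2A_5(q)$.
\medskip

\noindent Let us describe the earlier work. Vanhove \cite{V}, extending Segre \cite{Segre}, showed that a counterexample to Theorem \ref{thm:B} must be a hemisystem. The computer searches in \cite{BLL} exclude $q=3,5$. The graphs of negative type with $a_1=0$ or $c_2=1$ are studied in \cite{DV,Hi,HPW,IS,W97}, and we rely on these papers as well as \cite{W99}. The nonexistence of the family \eqref{eq:weng} and of the hemisystems has been asserted for $q>3$ in the note \cite{ADDM}, which deduces it from \cite{Tian} and leaves $q=3$ open. Our understanding is that the authors of \cite{ADDM} later warned that an error in the literature puts their conclusions in doubt. We use neither \cite{ADDM} nor \cite{Tian}, and our proof treats every $q$.

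Several of our tools are borrowed. The lattice spanned by the generators of a Hermitian variety was related to crystalline cohomology by Dummigan and Tiep \cite{DT}, and this point of view suggested the two signs. The analysis of carries in Section 4 is in the tradition of \cite{AS,BS}. The recovery of a polar space from closed subgraphs in Section 8 follows the pattern of \cite{Cam,IS,W99}.
\medskip

\noindent Here is the plan. Section 2 fixes notation. In Section 3 we state the vanishing theorem and deduce Theorem \ref{thm:B}. Sections 4--7 prove the vanishing theorem. In Section 8 we pass from the family \eqref{eq:weng} to hemisystems, and in Section 9 we prove Theorem \ref{thm:A}. Section 10 contains some problems.

\section{Preliminaries}

Let $\Gamma$ be a distance-regular graph with distance function $\partial$, diameter $D$, and intersection numbers $a_i,b_i,c_i$. It has {\it classical parameters} $(D,b,\alpha,\beta)$ whenever
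\begin{align*}
c_i=[i]\bigl(1+\alpha[i-1]\bigr),\qquad b_i=\bigl([D]-[i]\bigr)\bigl(\beta-\alpha[i]\bigr)\qquad(0\leq i\leq D),
\end{align*}
where $[i]=1+b+\cdots+b^{i-1}$. In this case
\begin{align}\label{eq:ai}
a_1=\beta-1+\alpha\bigl([D]-1\bigr),\qquad a_i=[i]\bigl(a_1-\alpha(1+b)[i-1]\bigr).
\end{align}

\begin{lemma}\label{lem:E}
{\rm (See \cite[Section~8.4]{BCN}.)} Assume that $\Gamma$ has classical parameters with $b<-1$. Then $b_1/b-1$ is an eigenvalue of $\Gamma$. The $(x,y)$-entry of its primitive idempotent is $\eta+\eta'b^{-\partial(x,y)}$, where $\eta,\eta'$ are constants and $\eta'\neq0$.
\end{lemma}

A nonempty set $\Delta$ of vertices is {\it strongly closed} whenever $x,y\in\Delta$ and $\partial(x,z)+\partial(z,y)\leq\partial(x,y)+1$ imply $z\in\Delta$. We identify $\Delta$ with the subgraph that it induces. The graph $\Gamma$ is {\it $D$-bounded} whenever any two vertices $x,y$ lie in a regular strongly closed subgraph of diameter $\partial(x,y)$.

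\begin{lemma}\label{lem:bounded}
{\rm (See \cite{HPW,LW,W97}.)} Assume that $\Gamma$ has classical parameters with $b<-1$ and $D\geq4$, and that $b_1>b_2$. Then $\Gamma$ is $D$-bounded and $\beta=\alpha(1+b^D)/(1-b)$.
\end{lemma}

Write $\mathbb N=\{0,1,2,\ldots\}$ and ${\bf 1}=(1,1,1)$. For $m\in\mathbb N^3$ we use the multi-index notation $|m|$, $m!$, $x^m$, and similarly $|N|$, $N!$, $M^N$ for $3\times3$ matrices. Vectors are rows. Let ${\rm row}(N)$ and ${\rm col}(N)$ be the vectors of row sums and column sums of $N$.

\section{The graph ${}^2A_5(q)$}

Throughout Sections 3--7, $q=p^e$ is a power of an odd prime $p$, and $\Bbbk$ is an algebraic closure of $\mathbb F_{q^2}$. A bar denotes the $q$th power map on $\mathbb F_{q^2}$.

Write the vectors of $\mathbb F_{q^2}^6$ as pairs $(x,y)$ of triples, and consider the skew-Hermitian form $x\,\overline{y'}^{\,T}-y\,\overline{x'}^{\,T}$. The vertex set $X$ of ${}^2A_5(q)$ consists of the totally isotropic $3$-spaces, and $\partial(L,L')=3-\dim(L\cap L')$. The following facts are in \cite[Section~9.4]{BCN}. We have
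\begin{align}\label{eq:size}
|X|=(q+1)(q^3+1)(q^5+1).
\end{align}
A maximal clique consists of the $q+1$ vertices that contain a given totally isotropic $2$-space. For each vertex $L$, each maximal clique has a unique vertex nearest to $L$.

For a $3\times3$ matrix $M$ let $L_M$ be the space of all vectors $(x,xM)$. The vertices at distance $3$ from $L_\infty=\{(0,y)\}$ are the $L_M$ with $M=\overline M^{\,T}$. Let $X_0$ be the set of these vertices. We identify $X_0$ with the set of Hermitian matrices.

\begin{definition}
A function from $X$ to an abelian group is called {\it null} whenever its sum over each maximal clique is zero.
\end{definition}

\begin{lemma}\label{lem:null}
The following hold.
\begin{enumerate}
\item[\rm (i)] A null function is determined by its restriction to $X_0$.
\item[\rm (ii)] The restriction to $X_0$ of a null function $X\to\mathbb Q$ is a linear combination of the functions $M\mapsto(-q)^{-{\rm rank}(M-M')}$, where $M'\in X_0$.
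\end{enumerate}
\end{lemma}
\begin{proof}
(i) A vertex at distance $i<3$ from $L_\infty$ lies in a maximal clique whose other vertices are at distance $i+1$. So each value of a null function is an integral combination of its values on $X_0$, with coefficients independent of the function.

(ii) The matrix $Z$ with entries $(-q)^{-\partial(L,L')}$ is in the Bose--Mesner algebra, and its rows and columns are null. Null functions lie in the eigenspace for the eigenvalue $-b_0/q$. Hence $Z$ is a nonzero multiple of the corresponding primitive idempotent, and its columns span the null functions. The map that sends $L$ to column $L$ of $Z$ is itself null. By the proof of (i), the columns indexed by $X_0$ suffice.
\end{proof}

For $f:X\to\Bbbk$ abbreviate $\langle f\rangle=\sum_{L\in X}f(L)$. Functions are multiplied pointwise. Thus $\langle f_1f_2f_3f_4\rangle$ is the pairing of $f_1\otimes f_2\otimes f_3\otimes f_4$ with $\sum_L L\otimes L\otimes L\otimes L$. Here is the vanishing theorem.

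\begin{theorem}\label{thm:C}
There are spaces $U^+,U^-$ of functions $X\to\Bbbk$ with the following properties.
\begin{enumerate}
\item[\rm (i)] The reduction modulo $p$ of any null function $X\to\mathbb Z$ lies in $U^++U^-$.
\item[\rm (ii)] Suppose that $f_1,f_2,f_3$ all lie in $U^+$ or all lie in $U^-$, and let $f_4\in U^++U^-$. Then
\begin{align*}
\langle f_1f_2\rangle=0,\qquad\qquad\langle f_1f_2f_3f_4\rangle=0.
\end{align*}
\end{enumerate}
\end{theorem}

\noindent We will finish the proof of Theorem \ref{thm:C} in Section 7. First we show how it is used.

\begin{proof}[Proof of Theorem \ref{thm:B}]
By \cite[Theorem~3]{V} or \cite[Theorem~1.1]{BLL}, a counterexample is a hemisystem, so $q$ is odd. Restricting to the vertices that contain a fixed totally isotropic $(D-3)$-space, we may assume that $D=3$. The function $f$ that is $1$ on the hemisystem and $-1$ elsewhere is null. Modulo $p$ write $f=f_++f_-$ with $f_\pm\in U^\pm$. By Theorem \ref{thm:C}(ii) and $f^2=1$,
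\begin{align*}
0=\langle f_+^2\rangle=\langle f_+^2f^2\rangle=\langle f_+^2f_-^2\rangle,
\qquad\quad
|X|=\langle f^4\rangle=6\langle f_+^2f_-^2\rangle
\end{align*}
in $\Bbbk$. So $p$ divides $|X|$, contrary to \eqref{eq:size}.
\end{proof}

\section{The polynomials $\varphi_\nu$}

Our goal in this section is to describe the integral null functions modulo $p$, on the set $X_0$.

Consider a sequence ${\bf N}=(N_0,\ldots,N_{e-1})$ of $3\times3$ matrices over $\mathbb N$. Its {\it weight} is $|{\bf N}|=\sum_s|N_s|$. Its {\it margins} are the vectors
\begin{align*}
u_s={\rm row}(N_s),\qquad u_{s+e}={\rm col}(N_s)\qquad(0\leq s<e).
\end{align*}
Its {\it exponent} is the vector $\nu$ obtained from $\sum_{s=0}^{2e-1}p^su_s$ by reducing each nonzero entry modulo $q^2-1$ into $\{1,\ldots,q^2-1\}$. A vector $\nu$ that arises in this way is called {\it admissible}. Write $\nu=\sum_{s=0}^{2e-1}p^s\nu_s$ with $\nu_s\in\{0,\ldots,p-1\}^3$. The subscripts of $u_s$ and $\nu_s$, and of $\kappa_s$ and $d_s$ below, are read modulo $2e$.

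\begin{lemma}\label{lem:type}
Let $\nu$ be admissible. There is a unique sequence of integers $d_s$ such that
\begin{align}\label{eq:type}
pd_{s+1}-d_s=|\nu_{s+e}|-|\nu_s|\qquad\mbox{for all $s$.}
\end{align}
It satisfies $d_{s+e}=-d_s$ and $|d_s|\leq2$. The margins of any ${\bf N}$ with exponent $\nu$ have the form
\begin{align}\label{eq:carry}
u_s=\nu_s+p\kappa_{s+1}-\kappa_s
\end{align}
for unique vectors $\kappa_s\in\mathbb N^3$, and $|\kappa_s|-|\kappa_{s+e}|=d_s$.
\end{lemma}
\begin{proof}
Both uniqueness claims hold because a periodic solution of $z_s=pz_{s+1}$ is zero. Let ${\bf N}$ have exponent $\nu$. Then $\sum_sp^su_s=\nu+(q^2-1)\kappa_0$ with $\kappa_0\in\mathbb N^3$. Define $\kappa_1,\ldots,\kappa_{2e}$ by \eqref{eq:carry}. These are the carries in the base $p$ addition $\kappa_0+\sum_sp^su_s=\nu+q^2\kappa_0$. So they lie in $\mathbb N^3$, and $\kappa_{2e}=\kappa_0$. Since $|u_s|=|u_{s+e}|$, the integers $d_s=|\kappa_s|-|\kappa_{s+e}|$ satisfy \eqref{eq:type}. Clearly $d_{s+e}=-d_s$.

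Let $d=\max_sd_s$. By \eqref{eq:type} we have $pd\leq d+3(p-1)$, so $d\leq3$. Moreover, $d_{s+1}=3$ implies $d_s=3$. So $d=3$ would make every $d_s$ equal to $3$, contrary to $d_{s+e}=-d_s$.
\end{proof}

We call $(d_s)$ the {\it type} of $\nu$. A sequence $\kappa=(\kappa_s)$ in $\mathbb N^3$ is called {\it tight} for $\nu$ whenever $|\kappa_s|=\max(d_s,0)$ for all $s$. Let $u_s(\kappa)$ denote the right-hand side of \eqref{eq:carry}.

\begin{lemma}\label{lem:tight}
Let $\nu$ be admissible. The sequences of least weight among those with exponent $\nu$ are precisely the sequences ${\bf N}$ that have margins $u_s(\kappa)$ for some tight $\kappa$. All matrix entries of such an ${\bf N}$ are less than $p$.
\end{lemma}
\begin{proof}
If ${\bf N}$ has exponent $\nu$, then by Lemma \ref{lem:type},
\begin{align*}
2|{\bf N}|=\sum_s|\nu_s|+(p-1)\sum_s|\kappa_s|,\qquad\quad|\kappa_s|\geq\max(d_s,0).
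\end{align*}
Next suppose that ${\bf N}$ has margins $u_s(\kappa)$ with $\kappa$ tight. Then $\sum_sp^su_s=\nu+(q^2-1)\kappa_0$. Some $\kappa_s$ is zero. In a coordinate where $\nu$ is zero we have $\kappa_s\leq p\kappa_{s+1}$ for all $s$, so every $\kappa_s$ vanishes in that coordinate. Hence ${\bf N}$ has exponent $\nu$.

For the first assertion, it remains to show that such an ${\bf N}$ exists. Start with $\kappa_{s_0}=0$ at an index where $d_{s_0}\leq0$, and work backwards. Given $\kappa_{s+1}$ of the required size, \eqref{eq:type} yields $|\nu_s+p\kappa_{s+1}|\geq\max(d_s,0)$. So we can choose $\kappa_s$ of the required size with $\kappa_s\leq\nu_s+p\kappa_{s+1}$ entrywise. After $2e$ steps we return to the zero vector. Now $u_s(\kappa)$ and $u_{s+e}(\kappa)$ are nonnegative with equal sums, so they are the margins of some $N_s$.

Finally, one of $\kappa_{s+1},\kappa_{s+e+1}$ is zero. So all row sums of $N_s$, or all column sums of $N_s$, are less than $p$.
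\end{proof}

Let $u,v\in\mathbb Z^3$, and assume that at least one of $u,v$ has all entries less than $p$. Define a polynomial over $\mathbb F_p$ in the entries of $M$ by
\begin{align*}
h(u,v)=\sum_{{\rm row}(N)=u,\ {\rm col}(N)=v}\frac{M^N}{N!}.
\end{align*}
The sum is over matrices with entries in $\mathbb N$, and may be empty.

\begin{definition}\label{def:phi}
For admissible $\nu$ define
\begin{align*}
\varphi_\nu=\sum_{\kappa\ {\rm tight}}\ \prod_{s=0}^{e-1}h\bigl(u_s(\kappa),u_{s+e}(\kappa)\bigr)^{p^s}.
\end{align*}
\end{definition}

\begin{proposition}\label{prop:span}
Let $f:X\to\mathbb Z$ be null. On $X_0$, the reduction of $f$ modulo $p$ is a $\Bbbk$-linear combination of the $\varphi_\nu$.
\end{proposition}
\begin{proof}
We use Dwork's splitting function \cite{Dw,AS}. The series
\begin{align*}
E(z)=\exp\Bigl(\sum_{i\geq0}z^{p^i}/p^i\Bigr)
\end{align*}
has coefficients in $\mathbb Z_p$, and the coefficient of $z^n$ is $1/n!$ for $n<p$. Let $\gamma$ be a zero of $\sum_iz^{p^i}/p^i$ with valuation $1/(p-1)$. Then $E(\gamma)$ is a primitive $p$th root of unity. For $z\in\mathbb F_{p^l}$ with Teichm\"uller lift $\hat z$, we have $E(\gamma)^{{\rm Tr}\,z}=\prod_{s<l}E(\gamma\hat z^{p^s})$. We work in the extension of $\mathbb Q_p$ generated by $\gamma$ and the lifts of $\mathbb F_{q^2}$.

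Let $\psi$ be the resulting additive character of $\mathbb F_q$. For $0\neq c\in\mathbb F_q$ we have $\sum_{z\in\mathbb F_{q^2}}\psi(cz\bar z)=-q$. Diagonalizing $M\in X_0$, we get
\begin{align*}
\sum_{v\in\mathbb F_{q^2}^3}\psi(vM\bar v^T)=q^6(-q)^{-{\rm rank}\,M}.
\end{align*}
So by Lemma \ref{lem:null}(ii), $f$ agrees on $X_0$ with a linear combination of the functions
\begin{align*}
\psi(vM\bar v^T)=\prod_{s=0}^{e-1}\prod_{i,j=1}^3E\Bigl(\gamma\,\bigl(\hat v_i\hat M_{ij}\hat v_j^{\,q}\bigr)^{p^s}\Bigr)=\sum_\nu\hat v^\nu F_\nu(M).
\end{align*}
Here $\nu$ runs over the admissible vectors, and
\begin{align*}
F_\nu(M)=\sum_{{\bf N}\ {\rm of\ exponent}\ \nu}\epsilon_{\bf N}\,\gamma^{|{\bf N}|}\prod_{s=0}^{e-1}\hat M^{p^sN_s}.
\end{align*}
The coefficient $\epsilon_{\bf N}$ lies in $\mathbb Z_p$, and equals $\prod_s1/N_s!$ if all entries of ${\bf N}$ are less than $p$. Let $w_\nu$ be the least weight that occurs in $F_\nu$. By Lemma \ref{lem:tight}, the function $\gamma^{-w_\nu}F_\nu$ has integral values, and it reduces to $\varphi_\nu$.

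The monomials $M^N$ with all entries of $N$ less than $q$ are linearly independent as functions on $X_0$, since $M_{ji}=M_{ij}^q$. By Lemma \ref{lem:tight}, each $\varphi_\nu$ is a nonzero combination of these monomials. A monomial that occurs determines ${\bf N}$ through its base $p$ digits, and hence determines $\nu$. So the $\varphi_\nu$ are linearly independent on $X_0$.

Write $f=\sum_\nu t_\nu\gamma^{-w_\nu}F_\nu$ on $X_0$. If some $t_\nu$ were not integral, we could divide by a coefficient of least valuation and reduce, to get a linear relation among the $\varphi_\nu$. So every $t_\nu$ is integral, and we may reduce the equation term by term.
\end{proof}

\section{The bundles $\cG_d$}

We next interpret the polynomials $h(u,v)$ as matrix entries of maps between vector bundles.

Let $W=\Bbbk^6$, with coordinates $(x,y)$. Let $Y$ be the Grassmannian of $3$-spaces in $W$. Let $\cS$ and $\cQ$ be the bundles with fibers $L$ and $W/L$ at $L\in Y$, and put $\cO(1)=\det\cS^*$. The canonical bundle of $Y$ is $\omega_Y=\cO(-6)$. A {\it pencil} is a projective line $\{L:L_2\subset L\subset L_4\}$ in $Y$, where $\dim L_i=i$.

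The spaces $L_M$ form an open set $Y_0\cong\mathbb A^9$. On $Y_0$, the coordinates $x_1,x_2,x_3$ form a frame of $\cS^*$. The classes $\xi_1,\xi_2,\xi_3$ of the last three basis vectors of $W$ form a frame of $\cQ$. We use the frame $\varepsilon=x_1\wedge x_2\wedge x_3$ of $\cO(1)$.

\begin{definition}
For an integer $d\geq0$ define
\begin{align*}
\cG_d=\Sym^d\cS^*\otimes\cO(1),\qquad\qquad\cG_{-d}=\Sym^d\cQ\otimes\cO(1).
\end{align*}
\end{definition}

\noindent For any $d\in\mathbb Z$, a frame of $\cG_d$ on $Y_0$ consists of the $x^m\xi^n\varepsilon$ with $|m|=\max(d,0)$ and $|n|=\max(-d,0)$.

Let $\iota:Y\to Y$ send $L$ to its orthogonal space for the alternating form $xy'^T-yx'^T$. Then $\iota(L_M)=L_{M^T}$. This form identifies $\iota^*\cS^*$ with $\cQ$. We obtain an isomorphism $\iota^*\cG_d\cong\cG_{-d}$ that interchanges $x$ with $\xi$ and fixes $\varepsilon$. Conjugation by $\iota$ induces an automorphism of ${\rm SL}(W)$.

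Let $\Fr:Y\to Y$ be the $\Bbbk$-morphism that raises coordinates to the $p$th power. For a bundle $\cE$ defined over $\mathbb F_p$ put $\cE^{(p)}=\Fr^*\cE$. Each local frame of $\cE$ gives a local frame of $\cE^{(p)}$, and the transition functions between these frames are $p$th powers. The {\it components} of a section of $\cE^{(p)}$ are always taken in such a frame.

The Cartier operator along the fibers of $\cS$ is an $\cO_Y$-linear map
\begin{align*}
C_{\cS}:\Sym\,\cS^*\otimes\cO(1)\to\bigl(\Sym\,\cS^*\otimes\cO(1)\bigr)^{(p)}.
\end{align*}
It sends $x^{(p-1){\bf 1}+pm}\varepsilon$ to $(x^m\varepsilon)^{(p)}$, and all other monomials to zero. It does not depend on the frame, and it kills derivatives along the fibers; see \cite[Section~1.3]{BK}.

\begin{definition}\label{def:kind}
Let $d,d'\in\mathbb Z$ with $d'\geq0$. Let $P$ be a homogeneous polynomial on $W$ of degree $3(p-1)+pd'-d$. Define $\Phi:\cG_d\to\cG_{d'}^{(p)}$ at the point $L$ by
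\begin{align*}
\Phi(g\,\varepsilon)&=C_{\cS}\bigl(g\,P|_L\,\varepsilon\bigr)&&\mbox{if $d\geq0$},\\
\Phi(w_1\cdots w_{-d}\,\varepsilon)&=C_{\cS}\bigl((\partial_{w_1}\cdots\partial_{w_{-d}}P)|_L\,\varepsilon\bigr)&&\mbox{if $d<0$},
\end{align*}
where $g\in\Sym^dL^*$ and $w_i\in W$. The second expression vanishes if some $w_i\in L$, so $\Phi$ is well defined. Such a map is said to be of the {\it first kind}. Its pullback under $\iota$ is said to be of the {\it second kind}.
\end{definition}

The definition uses no coordinates, so each kind is stable under ${\rm SL}(W)$. On $Y_0$, a given component of $\Phi(x^m\xi^n\varepsilon)$ has the form
\begin{align}\label{eq:comp}
\lambda\Bigl(x^m\,(\partial_y^nP)(x,xM)\Bigr)\qquad\mbox{or}\qquad\lambda\Bigl(\xi^n\,(\partial_y^mP)(\xi,\xi M^T)\Bigr)
\end{align}
for the first and second kind, respectively. Here $\lambda$ extracts the coefficient of a fixed monomial in $x$ or $\xi$.

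\begin{lemma}\label{lem:entries}
Let $u,v\in\{0,\ldots,p-1\}^3$ and $d,d'\in\mathbb Z$ satisfy $pd'-d=|v|-|u|$. There is a map $\cG_d\to\cG_{d'}^{(p)}$, of the first kind if $d'\geq0$ and of the second kind if $d'<0$, that sends
\begin{align*}
x^m\xi^n\varepsilon\mapsto\sum_{m',n'}h(u+pm'-m,\;v+pn'-n)\,\bigl(x^{m'}\xi^{n'}\varepsilon\bigr)^{(p)}.
\end{align*}
\end{lemma}
\begin{proof}
For $d'\geq0$ we have $n'=0$. Take $P=x^{(p-1){\bf 1}-u}y^v/v!$, and use the expansion
\begin{align*}
\frac{(xM)^{v-n}}{(v-n)!}=\sum_{{\rm col}(N)=v-n}x^{{\rm row}(N)}\frac{M^N}{N!}.
\end{align*}
For $d'<0$, apply this to $v,u,-d,-d'$ and pull back under $\iota$.
\end{proof}

We need some facts about the cohomology of products of the bundles $\cG_d$. For the rest of this section let $d_1,d_2,d_3,d_4$ be any integers of absolute value at most $2$, and put
\begin{align*}
\cF=\cG_{d_1}\otimes\cG_{d_2}\otimes\cG_{d_3}\otimes\cG_{d_4}\otimes\omega_Y.
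\end{align*}

\begin{lemma}\label{lem:coh}
The following hold.
\begin{enumerate}
\item[\rm (i)] If $d_1d_2\geq0$, then $H^i(Y,\cG_{d_1}\otimes\cG_{d_2}\otimes\omega_Y)=0$ for all $i$.
\item[\rm (ii)] If three of the $d_r$ are nonnegative or three are nonpositive, then $H^i(Y,\cF)=0$ for $i>0$, and $H^0(Y,\cF)$ is a semisimple ${\rm SL}(W)$-module.
\end{enumerate}
\end{lemma}
\begin{proof}
Applying $\iota$, we may assume that the integers in question are nonnegative. A tensor product of symmetric powers of $\cS^*$ has an equivariant filtration by the Schur bundles $\nabla_\mu(\cS^*)$, with the same partitions $\mu$ as in characteristic zero \cite[II.4.21]{J}.

On the variety of complete flags $L_1\subset\cdots\subset L_6=W$, let $(l_1,\ldots,l_6)$ denote the line bundle $\bigotimes_i(L_i/L_{i-1})^{-l_i}$. By Kempf's vanishing theorem \cite[II.4.5]{J}, for $k\geq0$ the bundle $\nabla_\mu(\cS^*)\otimes\Sym^k\cQ\otimes\cO(-l)$ has the same cohomology as
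\begin{align*}
(\mu_1-l,\ \mu_2-l,\ \mu_3-l,\ 0,\ 0,\ -k).
\end{align*}
We will use that $\cO(-1),\ldots,\cO(-n)$ have no cohomology on $\mathbb P^n$.

(i) Here $l=4$, $k=0$, $\mu_3=0$, and $\mu_2\leq2$. Forget $L_5,L_4$, and then $L_3$. The last step has fiber $\mathbb P(W/L_2)=\mathbb P^3$, on which the bundle is $\cO(-4)$. This contributes only the line $\det(W/L_2)$, in degree $3$. The resulting line bundle restricts to $\cO(\mu_2-3)$ on each $\mathbb P(W/L_1)=\mathbb P^4$. So it has no cohomology.

(ii) Here $l=2$, and $-k$ is the negative $d_r$ if there is one, and $k=0$ otherwise. First suppose that $\mu_3\leq1$. Forget $L_4$, and then $L_3$. The bundle is $\cO(\mu_3-2)$ on the fiber $\mathbb P(L_5/L_2)=\mathbb P^2$, so it has no cohomology.

Now suppose that $\mu_3\geq2$. The weight is dominant, so there is no higher cohomology. If $k>0$ then $|\mu|\leq6$, so $\mu=(2,2,2)$ and $H^0=\Sym^kW$. If $k=0$ then $|\mu|\leq8$, and $H^0$ is one of $\Bbbk$, $W^*$, $\bigwedge^2W^*$, $\Sym^2W^*$. Since $p$ is odd these induced modules are simple, so they are also Weyl modules. Hence there are no nonsplit extensions among them \cite[II.4.13]{J}, and $H^0(Y,\cF)$ is semisimple.
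\end{proof}

A section of $\cF$ can be evaluated at a point $L$, together with a vector in $L$ for each positive $d_r$ and a covector that vanishes on $L$ for each negative $d_r$. The value lies in the fiber of $\cO(-2)$.

\begin{lemma}\label{lem:pencil}
A global section of $\cF$ takes the value zero whenever the vectors span a space of dimension at most $2$ and the covectors span a space of dimension at most $2$. In particular, $H^0(Y,\cF)=0$ unless at least three $d_r$ are positive or at least three are negative.
\end{lemma}
\begin{proof}
Choose $L_2\subset L\subset L_4$ such that $L_2$ contains the vectors and the covectors vanish on $L_4$. Keep the vectors and covectors fixed, and let $L$ vary in this pencil. We get a section of $\cO(-2)$ on $\mathbb P^1$, which must be zero.
\end{proof}

\section{The trace functions $\tau_\nu$}

We now extend each $\varphi_\nu$ from $X_0$ to $X$. Put $\sigma=\iota\circ\Fr^e$. The set of fixed points of $\sigma$ on $Y$ is $X$. Each maximal clique is the set of fixed points on a $\sigma$-stable pencil.

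\begin{definition}
A {\it chain} consists of bundles $\cE_0,\ldots,\cE_e$ on $Y$ defined over $\mathbb F_p$, an isomorphism $\cE_e\cong\iota^*\cE_0$, and maps $\Phi_s:\cE_s\to\cE_{s+1}^{(p)}$ for $0\leq s<e$. Composing the maps $(\Fr^s)^*\Phi_s$ gives a map $\cE_0\to\sigma^*\cE_0$. At $L\in X$ this is an endomorphism of the fiber. Its trace, as a function of $L$, is the {\it trace function} of the chain.
\end{definition}

\noindent The trace function of a tensor product of chains is the product of the trace functions.

Let $Z$ be $Y$ or a pencil, and put $Z'=\Fr(Z)$. A map $\Phi:\cE\to\cE'^{(p)}$, followed by the Cartier operator of $Z$, gives a map
\begin{align*}
C_\Phi:H^0(Z,\cE\otimes\omega_Z)\to H^0(Z',\cE'\otimes\omega_{Z'}).
\end{align*}
The Cartier operator kills exact forms. So $C_\Phi(\rho)=0$ if the components of $\Phi(\rho)$ are exact on a dense open subset of $Z$.

\begin{lemma}\label{lem:WH}
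Consider a chain with trace function $\tau$, and let $Z$ be $Y$ or a $\sigma$-stable pencil. Assume that
\begin{enumerate}
\item[\rm (a)] $H^i(Z,\cE_0\otimes\omega_Z)=0$ for $i>0$;
\item[\rm (b)] for some $s$, the map $C_{\Phi_s}$ on $\Fr^s(Z)$ is zero.
\end{enumerate}
Then $\sum_{L\in Z\cap X}\tau(L)=0$.
\end{lemma}
\begin{proof}
We recall the Woods Hole formula \cite[Expos\'e~III, 6.12]{SGA}; see also \cite{Fu}. Let $\sigma$ be an endomorphism with zero differential of a smooth projective variety $Z$ over $\Bbbk$. Let $\mathcal H$ be a vector bundle with a map $u:\sigma^*\mathcal H\to\mathcal H$. Then
\begin{align*}
\sum_{\sigma(L)=L}{\rm tr}(u_L)=\sum_i(-1)^i\,{\rm tr}\bigl(u\circ\sigma^*\mid H^i(Z,\mathcal H)\bigr).
\end{align*}
Take $\mathcal H=\cE_0^*$, and let $u$ be the transpose of $\cE_0\to\sigma^*\cE_0$. By (a) and Serre duality, only $i=\dim Z$ contributes. The Cartier operator is the trace map of $\Fr$ for this duality \cite[Section~1.3]{BK}. So the transpose of $u\circ\sigma^*$ in top degree is the composite of $C_{\Phi_0},\ldots,C_{\Phi_{e-1}}$ and an isomorphism induced by $\iota$. It is zero by (b).
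\end{proof}

\begin{definition}\label{def:tau}
Let $\nu$ be admissible, with type $(d_s)$. Put $\cE_s=\cG_{d_s}$, and let $\Phi_s$ be the map that Lemma \ref{lem:entries} attaches to $\nu_s,\nu_{s+e},d_s,d_{s+1}$. By Lemma \ref{lem:type} this is a chain. Let $\tau_\nu$ be its trace function.
\end{definition}

\begin{proposition}\label{prop:tau}
The function $\tau_\nu$ is null, and it agrees with $\varphi_\nu$ on $X_0$.
\end{proposition}
\begin{proof}
Write the frame elements of $\cE_s$ as $x^{\kappa_s}\xi^{\kappa_{s+e}}\varepsilon$. By Lemma \ref{lem:entries}, the entries of $(\Fr^s)^*\Phi_s$ are $h(u_s(\kappa),u_{s+e}(\kappa))^{p^s}$. The isomorphism $\cE_e\cong\iota^*\cE_0$ interchanges $x$ and $\xi$. So the terms in the trace of the product are indexed by the tight sequences $\kappa$, and the trace is $\varphi_\nu$.

To show that $\tau_\nu$ is null, we apply Lemma \ref{lem:WH} to a pencil. On a pencil, $\cS^*$ and $\cQ$ are both isomorphic to $\cO(1)\oplus\cO\oplus\cO$. This gives (a).

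Since $d_e=-d_0$, there is an $s$ with $0\leq s<e$ such that $d_s=0$ or $d_sd_{s+1}<0$. In the first case the domain of $C_{\Phi_s}$ is $H^0(\mathbb P^1,\cO(-1))=0$. In the second case, applying $\iota$ if necessary, we may assume that $d_s<0$ and $\Phi_s$ is of the first kind, with polynomial $P$.

Choose coordinates in which the pencil is $M={\rm diag}(z,0,0)$. The summand $\cO(1)$ of $\cQ$ is spanned by $\xi_1$. The domain of $C_{\Phi_s}$ is spanned by the sections
\begin{align*}
z^i\xi^n\varepsilon\,dz,\qquad\qquad|n|=-d_s,\quad0\leq i<n_1.
\end{align*}
The first basis vector of $W$ has class $-z\xi_1$ in $\cQ$. So $z^i\xi^n$ is the product of $\xi_1$ and some constant vectors. Hence each component of its image is a coefficient, with respect to $x$, of $(\partial_{y_1}P')(x,xM)\,dz$, where $P'$ is a polynomial on $W$. We have
\begin{align*}
x_1\,(\partial_{y_1}P')(x,xM)=\frac{d}{dz}P'(x,xM),
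\end{align*}
so each of these coefficients is exact. This gives (b).
\end{proof}

\section{Products of four trace functions}

In view of Lemmas \ref{lem:coh} and \ref{lem:WH}, it remains to deal with $H^0(Y,\cF)$. The next proposition shows that this space is killed when the types change sign.

\begin{proposition}\label{prop:key}
For $1\leq r\leq4$ let $\Psi_r:\cG_{d_r}\to\cG_{d'_r}^{(p)}$ be a map of the first or second kind, where $|d_r|\leq2$. Assume that at least three $d_r$ are negative, and that $\Psi_1,\Psi_2$ are of the first kind. Put $\Psi=\Psi_1\otimes\Psi_2\otimes\Psi_3\otimes\Psi_4$. Then $C_\Psi$ vanishes on $H^0(Y,\cF)$.
\end{proposition}
\begin{proof}
Fix the integers $d_r,d'_r$. The sections killed by $C_\Psi$ for every allowed $\Psi$ form an ${\rm SL}(W)$-submodule of $H^0(Y,\cF)$. Consider the unipotent group of maps $(x,y)\mapsto(x,y+xB)$. It has a nonzero fixed vector in every simple module. So by Lemma \ref{lem:coh}(ii), it suffices to treat a section fixed by this group.

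The group acts on $Y_0$ by the translations $M\mapsto M+B$, and it fixes our frames and the volume form $dM$. So the section is given on $Y_0$ by a polynomial that does not involve $M$:
\begin{align*}
\rho\in R=\Bbbk\bigl[x^{(r)}_i,\ \xi^{(r)}_j\ :\ 1\leq r\leq4,\ 1\leq i,j\leq3\bigr].
\end{align*}
The superscript indicates the tensor factor. At most one $d_r$ is positive. So by Lemma \ref{lem:pencil}, $\rho$ vanishes wherever $\xi^{(1)},\ldots,\xi^{(4)}$ span a space of dimension at most $2$. Define
\begin{align*}
T_{ij}=\sum_{r=1}^4x_i^{(r)}\xi_j^{(r)},\qquad\qquad\delta=x_1^{(1)}x_2^{(2)}-x_2^{(1)}x_1^{(2)}.
\end{align*}
Over $R[1/\delta]$, the six equations $T_{ij}=0$ with $i\leq2$ can be solved for $\xi^{(1)},\xi^{(2)}$ as linear combinations of $\xi^{(3)},\xi^{(4)}$. This substitution turns $\rho$ into zero. Therefore
\begin{align}\label{eq:ideal}
\delta^l\rho=\sum_{i,j}T_{ij}\,g_{ij}
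\end{align}
for some $l\in\mathbb N$ and $g_{ij}\in R$.

Fix a component of $\Psi(\rho)$. It is given by polynomials $P_r$ and functionals $\lambda_r$ as in \eqref{eq:comp}. Those formulas make sense for all $m,n\in\mathbb N^3$. Put $R_0=\Bbbk[x^{(1)},x^{(2)}]$. Define a linear map $\Theta:R\to R_0[M]$ by sending a monomial to the product of its four expressions \eqref{eq:comp}, but with the functionals $\lambda_1,\lambda_2$ omitted. The component in question is $(\lambda_1\otimes\lambda_2)\Theta(\rho)\,dM$.

Since $\Psi_1,\Psi_2$ are of the first kind, $\Theta$ is $R_0$-linear. In either formula \eqref{eq:comp}, differentiating with respect to $M_{ij}$ has the same effect as multiplying the argument $x^m\xi^n$ by $x_i\xi_j$. Hence $\partial\Theta(g)/\partial M_{ij}=\Theta(T_{ij}g)$ for $g\in R$. By \eqref{eq:ideal},
\begin{align*}
\delta^l\,\Theta(\rho)=\sum_{i,j}\frac{\partial}{\partial M_{ij}}\Theta(g_{ij}).
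\end{align*}
Multiplication by $\delta^l$ is injective on $R_0$. So there is a linear functional $\lambda'$ on $R_0$ such that $\lambda'(\delta^lg)=(\lambda_1\otimes\lambda_2)(g)$ for all $g\in R_0$. Applying $\lambda'$ gives
\begin{align*}
(\lambda_1\otimes\lambda_2)\Theta(\rho)=\sum_{i,j}\frac{\partial}{\partial M_{ij}}\,\lambda'\Theta(g_{ij}).
\end{align*}
So each component of $\Psi(\rho)$ is exact on $Y_0$, and $C_\Psi(\rho)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $U^+$ be spanned by the $\tau_\nu$ whose type has $d_0\geq0$, and let $U^-$ be spanned by those with $d_0\leq0$.

(i) By Propositions \ref{prop:span} and \ref{prop:tau}, the reduction of an integral null function agrees on $X_0$ with a linear combination of the $\tau_\nu$. Both functions are null, so they agree on $X$ by Lemma \ref{lem:null}(i).

(ii) By linearity we may assume that each $f_r$ is one of the spanning functions $\tau_\nu$. We apply Lemma \ref{lem:WH} with $Z=Y$ to the tensor product of their chains. For $f_1f_2$, both hypotheses hold by Lemma \ref{lem:coh}(i).

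For $f_1f_2f_3f_4$, hypothesis (a) holds by Lemma \ref{lem:coh}(ii). Call an index $s$ {\it positive} (resp. {\it negative}) if at least three of the four types are positive (resp. negative) at $s$. If some $s$ with $0\leq s<e$ is neither, then (b) holds by Lemma \ref{lem:pencil}. Otherwise the indices $0$ and $e$ have opposite signs, and so do some consecutive indices $s,s+1$ between them.

Suppose that $s$ is negative and $s+1$ is positive. At least three of the four maps at step $s$ are then of the first kind. After renumbering the factors, Proposition \ref{prop:key} gives (b). If $s$ is positive and $s+1$ is negative, the same argument applies after pulling back under $\iota$.
\end{proof}

\noindent Theorem \ref{thm:B} is now proved as well.

\section{From the exceptional parameters to a hemisystem}

This section is devoted to the following result.

\begin{proposition}\label{prop:embed}
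Let $q\geq3$ be an odd integer. Assume that there is a distance-regular graph $\Gamma$ with classical parameters \eqref{eq:weng} and $D\geq4$. Then $q$ is a prime power and ${}^2A_5(q)$ has a hemisystem.
\end{proposition}

Fix such a graph $\Gamma$. In this section we abbreviate
\begin{align*}
t=(q-1)/2,\qquad\qquad n=q^2.
\end{align*}
From \eqref{eq:weng} we find that $c_i$ does not depend on $D$, and that
\begin{align*}
c_2=2t^2,\qquad c_3=\frac{(q^2-q+1)(n+1)}2,\qquad a_i+c_i=t\,\frac{n^i-1}{n-1}.
\end{align*}
In particular $b_1>b_2$, so $\Gamma$ is $D$-bounded by Lemma \ref{lem:bounded}. We call a strongly closed subgraph a {\it flat}. The flats of diameter $1,2,3$ are called {\it lines}, {\it quads}, {\it hexes}.

We review the basic properties of flats; compare \cite{W97,W99}. Let $x,y$ be adjacent vertices of a flat. Their common neighbors form a clique. So each neighbor of $x$ at distance $2$ from $y$ is adjacent to exactly $c_2-1>0$ neighbors of $y$ at distance $2$ from $x$. By double counting, the flat is regular. It follows that a flat of diameter $i$ is distance-regular with valency $a_i+c_i$, and has the parameters \eqref{eq:weng} with $i$ in place of $D$. {\it We may therefore assume that $D=4$.}

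A nonempty intersection of flats is a flat, and nested flats of equal diameter coincide. So $x,y$ lie in a unique flat $\Delta(x,y)$ of diameter $\partial(x,y)$, and it is contained in every flat that contains $x,y$. If a vertex $w$ outside a flat $\Delta$ has a neighbor $z\in\Delta$, then strong closure gives
\begin{align}\label{eq:gate}
\partial(w,y)=1+\partial(z,y)\qquad(y\in\Delta).
\end{align}
Taking $y$ far from $z$, we see that $\Delta$ and $w$ lie in a flat of diameter one larger.

Fix a vertex $x$. Any two lines on $x$ lie in a unique quad, and any three lie in a hex. A quad on $x$ contains $n+1$ lines on $x$, and a hex on $x$ contains $n^2+n+1$. Thus each hex on $x$ gives a projective plane. Consequently the lines, quads, and hexes on $x$ are the points, lines, and planes of a projective $3$-space $\Pi_x$ of order $n$.

A line has $t+1$ vertices. A quad has $v_2=(q+1)(q^3+1)/2$ vertices, of which $n(n+1)/2$ are at distance $2$ from a given one. A hex has $v_3=(q^5+1)v_2$ vertices.

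\begin{lemma}\label{lem:eig}
Let $\Delta$ be a flat of diameter $i\in\{2,3\}$, with adjacency matrix $A$. Put $\theta=-tq-1$ if $i=2$, and $\theta=-tq(n+1)-1$ if $i=3$. For a vertex $w$ of $\Gamma$, let $u$ be a linear combination of the functions $1$ and $y\mapsto(-q)^{-\partial(w,y)}$ on $\Delta$. Then $Au-\theta u$ is a constant $c$, and
\begin{align*}
\frac{q^{2i-1}+1}{2}\sum_{y\in\Delta}u(y)=c\,v_i.
\end{align*}
\end{lemma}
\begin{proof}
Let $E$ and $E'$ be the idempotents of $\Gamma$ and $\Delta$ from Lemma \ref{lem:E}. The eigenvalue for $E'$ is $\theta$. The principal submatrix of $E$ on $\Delta$ is a linear combination of $E'$ and the all-ones matrix. Since $E$ is positive semidefinite, the restriction to $\Delta$ of any column of $E$ lies in the column space of this submatrix. So $u$ is the sum of a constant and a vector in the $\theta$-eigenspace of $A$. This gives the first claim. For the second, sum over $\Delta$ and use $a_i+c_i-\theta=(q^{2i-1}+1)/2$.
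\end{proof}

\begin{lemma}\label{lem:quad}
Let $\Delta$ be a quad in a hex $\Omega$. Each vertex of $\Omega$ is within distance $2$ of $\Delta$. Let $w\in\Omega$ be at distance $2$ from $\Delta$, and put $N=\{y\in\Delta:\partial(w,y)=2\}$. Then each vertex of $\Delta\setminus N$ has $(n+1)/2$ neighbors in $N$, and exactly $n+1$ quads of $\Omega$ on $w$ meet $\Delta$.
\end{lemma}
\begin{proof}
We prove the claims about $w$ first. For $y\in N$ the quad $\Delta(w,y)$ meets $\Delta$ in a line, as we see in $\Pi_y$. So $y$ has $t$ neighbors in $N$. Only the distances $2,3$ occur between $w$ and $\Delta$. Hence Lemma \ref{lem:eig} applies to the characteristic function of $N$, with $c=t-\theta=(n+1)/2$. This gives the number of neighbors, and also $|N|=(t+1)(n+1)$. The quads of $\Omega$ on $w$ that meet $\Delta$ partition $N$ into lines, so there are $n+1$ of them.

By \eqref{eq:gate}, $v_2tn^2$ vertices of $\Omega$ are at distance $1$ from $\Delta$. A vertex $y\in\Delta$ is at distance $2$ from $(n^2+n)\cdot n(n+1)/2$ vertices of $\Omega\setminus\Delta$. Of these, $t(n+1)\cdot tn^2$ have a neighbor in $\Delta$. Since $(n+1)/2=t^2+(t+1)^2$, there remain $n^2(n+1)(t+1)^2$. Dividing by $|N|$, we find that $v_2(t+1)n^2$ vertices of $\Omega$ are at distance $2$ from $\Delta$. We have now counted $v_2(1+qn^2)=v_3$ vertices, which is all of $\Omega$.
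\end{proof}

\begin{lemma}\label{lem:hex}
Let $w$ be a vertex at distance $2$ from a hex $\Omega'$. The quads on $w$ that meet $\Omega'$ have a line in common.
\end{lemma}
\begin{proof}
For $i=2,3,4$ let $N_i$ be the set of vertices of $\Omega'$ at distance $i$ from $w$. For $y\in N_2$ the quad $\Delta(w,y)$ meets $\Omega'$ in a line. So $y$ has $t$ neighbors in $N_2$ and $t(n^2+n)$ neighbors in $N_3$. For $y\in N_3$ the hex $\Delta(w,y)$ meets $\Omega'$ in a quad. So $y$ has $(n+1)/2$ neighbors in $N_2$, by Lemma \ref{lem:quad}. Hence $|N_3|=(q-1)n|N_2|$.

Apply Lemma \ref{lem:eig} to the function $u$ with values $n,-q,1$ on $N_2,N_3,N_4$. Evaluating at a vertex of $N_2$ gives $c=(t+1)n$. Therefore
\begin{align*}
v_2(q+1)n=\sum_{y\in\Omega'}u(y)=v_3-(n-1)^2|N_2|.
\end{align*}
This gives $|N_2|=(t+1)(n^2+n+1)$. So the quads on $w$ that meet $\Omega'$ form a set $\mathcal L$ of $n^2+n+1$ lines of $\Pi_w$.

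A hex on $w$ that meets $\Omega'$ does so in a quad. By Lemma \ref{lem:quad}, a plane of $\Pi_w$ that contains one member of $\mathcal L$ therefore contains exactly $n+1$. Each member lies in $n+1$ planes, so it meets all $n^2+n$ other members. Mutually intersecting lines are concurrent or coplanar, and the members of $\mathcal L$ are not coplanar.
\end{proof}

\begin{lemma}\label{lem:one}
Let $\Delta$ be a quad in a hex $\Omega$, and let $w\in\Omega\setminus\Delta$. There is a line $\ell_0\subset\Omega$ on $w$ such that a quad of $\Omega$ on $w$ meets $\Delta$ if and only if it contains $\ell_0$.
\end{lemma}
\begin{proof}
If $w$ has a neighbor $z\in\Delta$, take $\ell_0=\Delta(w,z)$ and use \eqref{eq:gate}. Otherwise choose a hex $\Omega'$ with $\Omega\cap\Omega'=\Delta$. By \eqref{eq:gate}, a neighbor of $w$ in $\Omega'$ would lie on a shortest path from $w$ to a vertex of $\Delta$, and hence in $\Omega\cap\Omega'$. So $w$ is at distance $2$ from $\Omega'$. By Lemmas \ref{lem:quad} and \ref{lem:hex}, the $n+1$ quads of $\Omega$ on $w$ that meet $\Delta$ have a common line $\ell_0$. They are all the quads of $\Omega$ that contain $\ell_0$.
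\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:embed}]
Fix a hex $\Omega$. Define a geometry $\mathcal P$ whose points are the quads of $\Omega$ and whose lines are the lines of $\Omega$, with incidence given by containment. Each line has $n+1$ points. Two distinct points are collinear exactly when the quads meet, and then they lie on a unique line.

Let $\Delta$ be a quad and $\ell$ a line of $\Omega$ not contained in $\Delta$. Apply Lemma \ref{lem:one} to a vertex $w\in\ell\setminus\Delta$. We see that $\Delta$ is collinear with all points of $\ell$ if $\ell=\ell_0$, and with exactly one otherwise. The lemma also shows that no point is collinear with all others. So $\mathcal P$ is a nondegenerate polar space \cite{BuS}.

For $x\in\Omega$, the quads of $\Omega$ on $x$ form a projective plane $\pi_x$ in $\mathcal P$. By Lemma \ref{lem:one} this singular subspace is maximal, so $\mathcal P$ has rank $3$. By the classification of Tits \cite{Tits}, $\mathcal P$ is a classical polar space over a field of order $n$. Such a space has $(n^2+n+1)(n^{2+\epsilon}+1)$ points, where $\epsilon\in\{0,\frac12,1,\frac32,2\}$. The value $\epsilon=\frac12$ occurs only for the Hermitian space of vector dimension $6$. The number of quads in $\Omega$ is $(n^2+n+1)v_3/v_2$, so $\epsilon=\frac12$.

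Thus $q$ is a prime power, and the planes $\pi_x$ are distinct vertices of ${}^2A_5(q)$. A line $\ell$ of $\mathcal P$ lies in $\pi_x$ if and only if $x\in\ell$. So each maximal clique contains exactly $t+1=(q+1)/2$ of the $\pi_x$.
\end{proof}

\section{The classification}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorem \ref{thm:B} and Proposition \ref{prop:embed}, $\Gamma$ does not have the parameters \eqref{eq:weng} with $q$ odd. There are three cases.

First assume that $a_1\neq0$ and $c_2>1$. Then the result follows from the theorem of Weng \cite{W99} stated in Section 1.

Next assume that $a_1=0$ and $c_2>1$. Since $c_2=(1+b)(1+\alpha)$ we have $\alpha\neq0$, so $a_2\neq0$ by \eqref{eq:ai}. Under these conditions Hiraki \cite{Hi} showed that $(b,\alpha,\beta)$ is one of
\begin{align*}
\bigl(-2,\,-3,\,-1-(-2)^D\bigr),\qquad\quad\Bigl(-3,\,-2,\,-\frac{1+(-3)^D}{2}\Bigr).
\end{align*}
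The second is \eqref{eq:weng} with $q=3$. The first gives the intersection array of ${\rm Her}_2(D)$, which determines that graph \cite{IS}.

Finally assume that $c_2=1$, so that $\alpha(1+b)=-b$. If $b_1>b_2$, then Lemma \ref{lem:bounded} and \eqref{eq:ai} give $a_1+1=-b/(1-b)$, which is not an integer. So $b_1=b_2$ and $a_1=a_2$. Now \eqref{eq:ai} gives $a_1=-1-b>0$ and $a_i=a_1c_i$ for all $i$. Since $c_2=1$, the graph $\Gamma$ is the collinearity graph of a thick regular near $2D$-gon. By De Bruyn and Vanhove \cite{DV}, a $Q$-polynomial graph of this sort with $D\geq4$ is a Hamming graph or a dual polar graph. These have $c_2>1$, a contradiction.
\end{proof}

A {\it parallelogram} of length $i\geq2$ consists of vertices $x,y,z,w$ such that $\partial(x,y)=\partial(z,w)=1$, $\partial(x,w)=i$, and $\partial(x,z)=\partial(y,z)=\partial(y,w)=i-1$.

\begin{corollary}
Let $\Gamma$ be a nonbipartite $Q$-polynomial distance-regular graph with $D\geq4$ and no parallelograms. Then $\Gamma$ is an odd polygon, a folded $(2D+1)$-cube, an Odd graph, a Hamming graph, a dual polar graph, or a Hermitian forms graph.
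\end{corollary}
\begin{proof}
By \cite{LW}, $\Gamma$ is almost bipartite, or a Hamming graph, or a dual polar graph, or of negative type. By \cite{LT}, the almost bipartite case gives the first three graphs in the list. For negative type use Theorem \ref{thm:A}.
\end{proof}

\section{Directions for future research}

The assumption $D\geq4$ is essential to our proof of Lemma \ref{lem:one}. So the following question is not settled here.

\begin{problem}
Is there a distance-regular graph with the parameters \eqref{eq:weng} and $D=3$? By Theorem \ref{thm:B}, it could not come from a hemisystem.
\end{problem}

\begin{problem}
It is conjectured in \cite{BLL} that the symplectic dual polar graph of diameter $3$ has no hemisystem. On the Lagrangian Grassmannian we have $\cQ\cong\cS^*$, so the two signs in Theorem \ref{thm:C} cannot be told apart. Find a substitute for that theorem.
\end{problem}

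\begin{problem}
For a classical graph over a field of characteristic $p$, describe the reduction modulo $p$ of the integral vectors in the fundamental module of \cite{T}, and in its analog inside $V^{\otimes4}$. Which other graphs satisfy vanishing rules like Theorem \ref{thm:C}?
\end{problem}

\end{document}
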